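\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{Teich(S)}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\jet}[1]{[\![#1]\!]}

\title[Power Saving in Orbit Counting]{Power Saving in Orbit Counting for Subgroups of Mapping Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the orbit growth of a nonelementary subgroup $G<Mod(S)$ in the Teichm\"uller metric has a purely exponential asymptotic with a power saving error term if and only if $G$ is statistically convex cocompact. This covers every convex cocompact subgroup. For these groups, and for $Mod(S)$ itself, we also count closed geodesics with a power saving. For every nonelementary $G$, we show that the normalized orbit count converges.
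\end{abstract}

\maketitle
\tableofcontents

\section{Statement of Results}

Counting problems in Teichm\"uller space are modelled on those for discrete groups in negative curvature. There the main terms are due to Margulis \cite{Ma} and, in great generality, to Roblin \cite{Ro}. Exponentially small relative errors are known only in special situations, such as compact negatively curved surfaces \cite{Do,PS}. We determine exactly which nonelementary subgroups of a mapping class group have such an error term.

Let $S$ be a closed surface of genus at least $2$ and $d$ the Teichm\"uller metric on $\T$. Let $G<Mod(S)$ be nonelementary, meaning that it contains two independent pseudo-Anosov elements. For $H\subset G$ let $h(H)$ be the exponent of convergence of $\sum_{g\in H}e^{-sd(x,gx)}$, and put $h=h(G)\in(0,\infty)$. Let
$$N_G(x,y,R)=|\{g\in G: d(x,gy)\le R\}|=|Stab_G(y)|\cdot|B_R(x)\cap Gy|.$$
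Gekhtman \cite{Ge} proved that $e^{-hR}N_G(x,y,R)$ has a positive limit when $G$ is convex cocompact and has an axis in the principal stratum. Gekhtman and Ma \cite{GM} extended this to all $G$ with finite Bowen--Margulis measure. Both results rest on nonarithmeticity of the length spectrum, of which a complete proof was given by Choi and Kim \cite{CK}. Neither gives a rate. For $G=Mod(S)$ the asymptotic is due to Athreya, Bufetov, Eskin and Mirzakhani \cite{ABEM}. Arana-Herrera \cite{AH} obtained a power saving in that case from exponential mixing of the Masur--Veech measure.

Fix $o\in\T$. Let $\mathcal O_M$ be the set of $g\in G$ such that some geodesic from $B_M(o)$ to $B_M(go)$ has its interior outside the $M$-neighborhood of $Go$. Following \cite{ACT,Ya}, call $G$ \emph{statistically convex cocompact} if $h(\mathcal O_M)<h$ for some $M>0$. This does not depend on $o$. Examples are the convex cocompact subgroups, $Mod(S)$ itself \cite{EMR,ACT}, and further groups constructed in \cite{Ya}.

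\begin{thm}\label{main}
For a nonelementary $G<Mod(S)$ the following are equivalent.
\begin{enumerate}
\item[(a)] $G$ is statistically convex cocompact.
\item[(b)] There are $\kappa>0$ and a positive, continuous, $G$-invariant function $\Lambda$ such that for all $x,y\in\T$
$$N_G(x,y,R)=\Lambda(x)\Lambda(y)e^{hR}+O_{x,y}(e^{(h-\kappa)R}).$$
\item[(c)] For some $x,y$ and some $c,\kappa>0$ we have $N_G(x,y,R)=ce^{hR}+O(e^{(h-\kappa)R})$.
\end{enumerate}
\end{thm}

By a \emph{closed geodesic} we mean a $G$-orbit of oriented axes of pseudo-Anosov elements of $G$. Its length is the least positive distance by which an element of $G$ translates the axis. If $G$ is torsion free, closed geodesics correspond to conjugacy classes of primitive pseudo-Anosov elements, and length is the logarithm of the dilatation. Write $\mathrm{li}(u)=\int_2^u dt/\log t$.

\begin{thm}\label{closed}
Let $G$ be nonelementary and statistically convex cocompact. There is $\kappa>0$ such that, for all large $M$, the number of closed geodesics of length at most $R$ having a lift that meets $B_M(o)$ is
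$$\mathrm{li}(e^{hR})+O_M(e^{(h-\kappa)R}).$$
If $G$ is convex cocompact or $G=Mod(S)$, the same formula counts all closed geodesics of length at most $R$.
\end{thm}

For $Mod(S)$ the main term is due to Eskin and Mirzakhani \cite{EM}. To our knowledge the error term is new in that case too. Our exponents $\kappa$ are not explicit. If no rate is asked for, every hypothesis beyond nonelementarity can be dropped.

\begin{thm}\label{limit}
For every nonelementary $G<Mod(S)$ and all $x,y\in\T$,
$$\lim_{R\to\infty}e^{-hR}N_G(x,y,R)=\Lambda(x)\Lambda(y),$$
where $\Lambda$ is continuous, $G$-invariant, and either positive or identically zero.
\end{thm}

The proofs use neither strata nor the Hodge norm. We write $e^{d(x,y)}$ as a maximum of intersection numbers. Near the endpoints of an axis the intersection pairing has finite rank, so a large semigroup in $G$ acts by matrices. The projections of Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS} give an exact decomposition of elements of $G$ into words in this semigroup, over a countable alphabet. As in Lalley's work \cite{La}, the Poincar\'e series is then a matrix coefficient of the resolvent of a transfer operator.

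We bound the resolvent by a version of Dolgopyat's method \cite{Do}, using cylinders as Stoyanov does \cite{St}. Other versions treat countable alphabets \cite{AGY,LP} and Anosov subgroups of Lie groups \cite{DMS,CS}. The nondegeneracy that the method needs comes from the convexity argument of \cite{CK}. The implication (c)$\Rightarrow$(a) is an analogue of Kendall's theorem on renewal sequences \cite{Ken}.

\section{Background on Teichm\"uller Theory}

Let $MF$ be the space of nonzero measured foliations, identified with measured laminations. Let $i$ be the intersection number and $E_x(\xi)=\sqrt{Ext_x(\xi)}$. The inequalities of Minsky \cite{Mi1} and Kerckhoff \cite{Ker} read
\begin{equation}\label{ext}
i(\eta,\xi)\le E_x(\eta)E_x(\xi),\qquad E_z(\xi)\le e^{d(x,z)}E_x(\xi).
\end{equation}
A unit speed geodesic $\gamma$ has backward and forward foliations $\gamma^-,\gamma^+$ with
\begin{equation}\label{geod}
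i(\gamma^-,\gamma^+)=1,\qquad E_{\gamma(t)}(\gamma^\pm)=e^{\mp t}.
\end{equation}
The point $\gamma(0)$ and the projective class of $\gamma^+$ can be prescribed \cite{HM}.

For a pseudo-Anosov $g$ let $g^\pm$ be the foliations of its axis. They are minimal, filling and uniquely ergodic, so $i(g^\pm,\xi)=0$ only for multiples $\xi$ of $g^\pm$. The limit set of $G$ in $PMF$ is perfect, $G$ acts minimally on it, and the pairs $([g^-],[g^+])$ with $g\in G$ are dense in its square (see \cite{McP,CK}). Let $\cC\subset MF$ be the cone over the limit set.

Let $Y$ be a geodesic in a thick part, and let $Y(\bar t(z))$ be a point of $Y$ nearest to $z$. We use a standard form of Minsky's contraction theorem \cite{Mi2}.

\begin{lem}\label{contract}
There is $C_0$, depending only on the thick part, such that if $|\bar t(x)-\bar t(z)|>C_0$, then $[x,z]$ passes within $C_0$ of $Y(t)$ for every $t$ between $\bar t(x)$ and $\bar t(z)$.
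\end{lem}

If $G$ is convex cocompact, the segments $[o,go]$ stay a bounded distance from $Go$. Applying the lemma to them shows that $\mathcal O_M$ is finite for large $M$, so $G$ is statistically convex cocompact.

Now let $Y$ be the axis of a pseudo-Anosov element of $G$. Let $\mathbf Y$ consist of the $G$-translates of $Y$, as unoriented lines, and the points of $\T$, as one-point spaces. Distinct translates have uniformly bounded projections to one another. With Lemma \ref{contract} and proper discontinuity, this gives the usual projection axioms for nearest point projections in $\mathbf Y$. The following theorem therefore applies.

\begin{thm}[{\cite[Theorem 4.1, Lemma 4.13]{BBFS}}]\label{proj}
There are $\Theta>0$ and $G$-equivariant nonempty sets $\pi_W(X)\subset W$, for distinct $X,W\in\mathbf Y$, lying within $\Theta$ of the nearest point projections, with the following property. Put $d_W(X,X')=\mathrm{diam}(\pi_W(X)\cup\pi_W(X'))$. For distinct $X,W,W'$,
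$$d_W(X,W')>\Theta\quad\Longrightarrow\quad\pi_{W'}(X)=\pi_{W'}(W).$$
\end{thm}

\begin{thm}[{\cite[Theorem C]{Ya}}]\label{yang}
If $G$ is statistically convex cocompact, there is $\epsilon>0$ with the following property. Given $g_*\in G$, let $H$ be the set of $g$ for which there is no $u\in G$ with both $uo$ and $ug_*o$ within $\epsilon$ of $[o,go]$. Then $h(H)<h$.
\end{thm}

Finally we recall Landau's Tauberian theorem. It is proved by shifting the contour in Perron's formula for an iterated primitive and then taking finite differences.

\begin{lem}\label{tauber}
Let $m$ be a positive measure on $[0,\infty)$ whose Laplace transform $\hat m$ converges for $\Re s>h$. Suppose that $\hat m(s)-c/(s-h)$ extends holomorphically to $\Re s>h-\kappa$ and is $O((1+|s|)^k)$ there. Then $m[0,R]=(c/h)e^{hR}+O(e^{(h-\kappa')R})$, where $\kappa'>0$ depends only on $h,\kappa,k$.
\end{lem}

\section{The Rank of the Intersection Pairing}

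The \emph{rank} of $i$ on $X\times X'$ is the dimension of the span of the functions $i(\cdot,\xi)|_X$, $\xi\in X'$. For a train track $\mathfrak t$ let $MF(\mathfrak t)$ be the polyhedral cone of laminations that it carries.

\begin{lem}\label{linear}
Let $\eta_0,\xi_0$ be nonproportional foliations of pseudo-Anosov elements. There are a neighborhood $U$ of $\eta_0$ and finitely many cones $MF(\mathfrak t_j)$, covering a neighborhood $U'$ of $\xi_0$, such that $i(\eta,\cdot)$ is linear on each $MF(\mathfrak t_j)$ for every $\eta\in U$. In particular $i$ has finite rank on $U\times U'$.
\end{lem}

\begin{proof}
Fix a hyperbolic metric. The complementary regions of $\xi_0$ are ideal polygons, so only finitely many maximal geodesic laminations $\mu_j$ contain its support. Define $\mu'_k$ likewise for $\eta_0$. No $\mu_j$ shares a leaf with a $\mu'_k$, since every leaf of $\mu_j$ accumulates exactly on the support of $\xi_0$, and similarly for $\mu_k'$. By compactness, they cross at angles bounded below by some $\vartheta>0$.

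Choose nearly geodesic train tracks $\mathfrak t_j$ closely approximating the $\mu_j$ (see \cite[\S8.9]{Th}, \cite{PH}). If $\xi_n\to\xi_0$, every Hausdorff limit of the supports contains the support of $\xi_0$, and so lies in some $\mu_j$. Hence the $MF(\mathfrak t_j)$ cover a neighborhood of $\xi_0$. For the same reason, the leaves of any $\eta$ near $\eta_0$ cross each $\mathfrak t_j$ at angles at least $\vartheta/2$.

A path in $\mathbb H^2$ of sufficiently small curvature that crosses a geodesic at such an angle never meets it again. So curves carried by $\mathfrak t_j$ form no bigons with $\eta$. Thus $i(\eta,\xi)=\sum_e\xi(e)\eta(e)$ on $MF(\mathfrak t_j)$, where $\xi(e)$ is the weight of the branch $e$ and $\eta(e)$ is its transverse measure.
\end{proof}

Let $r$ be the least rank of $i$ on $(\cC\cap U)\times(\cC\cap U')$, over all open cones $U,U'$ meeting $\cC$. By the lemma, $r<\infty$. The next proposition is in substance contained in the proof of the main theorem of \cite{CK}. We give a variant of that argument.

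\begin{prop}\label{rank}
We have $r\ge2$.
\end{prop}

\begin{proof}
Suppose that $U,U'$ give rank at most one. Take a pseudo-Anosov $g\in G$ with $g^-\in U$ and $g^+\in U'$, and a foliation $\xi$ of an independent pseudo-Anosov element of $G$. Put $\varphi=i(g^-,\cdot)$ and $\xi_n=g^n\xi/\varphi(g^n\xi)$, so that $\xi_n\to g^+$.

By Lemma \ref{linear} there is an infinite set $I$ such that the $\xi_n$, $n\in I$, lie in one cone $MF(\mathfrak t)$ on which $\varphi$ is linear. Shrink $I$ so that the span of these vectors has the least possible dimension. Every infinite subset of $I$ then gives the same span. Fix $m\in I$ and put $\psi=i(\xi_m,\cdot)$.

Choose $k$ with $g^{-k}\xi_m\in U$. For large $n$ we have $g^{-k}\xi_n\in U'$. The minor of $i$ with rows $g^{-k}\xi_m,g^{-k}g^-$ and columns $g^{-k}\xi_n,g^{-k}g^+$ vanishes. This says that $\psi(\xi_n)=c\,\varphi(\xi_n)$, where $c=i(\xi_m,g^+)>0$.

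Apply Lemma \ref{linear} to $\xi_m,g^+$, and recall that changes of train track coordinates are piecewise linear. We find that $\psi$ is linear, and hence equal to $c\varphi$, on the convex cone $K\subset MF(\mathfrak t)$ generated by some infinite set of the $\xi_n$, $n\in I$. The span of $K$ contains $\xi_m$. So if $\zeta$ is in the relative interior of $K$, then $\zeta+\epsilon\xi_m\in K$ for small $\epsilon>0$. Since $\psi$ is convex on $MF(\mathfrak t)$ \cite[Theorem A.1]{Mir} and $\psi(\xi_m)=0$,
$$c\varphi(\zeta)+c\epsilon=\psi(\zeta+\epsilon\xi_m)\le\psi(\zeta)=c\varphi(\zeta),$$
a contradiction.
\end{proof}

\section{Fixing the Cones and Constants}

Choose a pseudo-Anosov $f\in G$ with $f^-,f^+$ in a pair of cones realizing $r$, and let $Y$ be its axis. We may assume that the translation length $\ell_0$ of $f$ is the least among elements of $G$ translating $Y$. Let $F<G$ be the finite group fixing $Y$ pointwise. It fixes $f^\pm$, and the stabilizer of the oriented line $Y$ is $\langle f\rangle F$. From now on $o=Y(0)$ and $\|g\|=d(o,go)$.

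The cones
$$U^\pm(\varepsilon)=\{\xi: i(\xi,f^\pm)<\varepsilon\, i(\xi,f^\mp)\}$$
shrink projectively to $f^\pm$ as $\varepsilon\to0$. Put $U^\pm=U^\pm(\varepsilon)$ and $\cC^\pm=\cC\cap U^\pm$. We fix $\varepsilon$ so small that:
\begin{itemize}
\item $i$ has finite rank on $U^-\times U^+$ and rank $r$ on $\cC^-\times\cC^+$;
\item every pair in $\overline{U^-}\times\overline{U^+}$ fills $S$;
\item for all $\eta\in U^-$ and $\xi\in U^+$,
\begin{equation}\label{half}
i(\eta,\xi)\ge\tfrac12E_o(\eta)E_o(\xi).
\end{equation}
\end{itemize}
For $X\subset U^-$ and $\xi,\xi'\in U^+$ define
$$[\eta,\eta';\xi,\xi']=\log\frac{i(\eta,\xi)\,i(\eta',\xi')}{i(\eta,\xi')\,i(\eta',\xi)},\qquad D_X(\xi,\xi')=\sup_{\eta,\eta'\in X}|[\eta,\eta';\xi,\xi']|\le\log4 .$$

\begin{lem}\label{shrink}
There is $\varepsilon'<\varepsilon$ such that $D_{X\cap U^-(\varepsilon')}\le\frac12D_X$ for $X=U^-$ and for $X=\cC^-$.
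\end{lem}

\begin{proof}
Scale so that $i(f^-,\xi)=i(f^-,\xi')=1$, and let $v=i(\cdot,\xi)-i(\cdot,\xi')$. Then $v(f^-)=0$. By \eqref{half}, $D_{X'}(\xi,\xi')\asymp\sup_{X'}|v|/E_o$ with absolute constants whenever $f^-\in X'\subset U^-$. The functions $v/E_o$ on $X$ lie in a finite dimensional space of bounded, continuous, scale invariant functions. Its unit ball for the supremum norm is equicontinuous at $f^-$.
\end{proof}

\begin{lem}\label{cones}
There is $T_0\ge4$ such that the following statements hold, together with their mirror images under reversal of $Y$.
\begin{enumerate}
\item[(i)] If $\bar t(x)\le-T_0$ and $\xi\in U^+$, then $E_x(\xi)\ge\frac12e^{d(x,o)}E_o(\xi)$. Moreover $E_x(\xi)=i(\eta,\xi)$ for some $\eta\in U^-$ with $E_x(\eta)=1$.
\item[(ii)] If $\bar t(x)\le-T_0$ and $\bar t(z)\ge T_0$, the geodesic $\gamma$ from $x$ to $z$ has $\gamma^\pm\in U^\pm$.
\item[(iii)] If $\bar t(go)\ge T_0$ and $\bar t(g^{-1}o)\le-T_0$, then $g^{\pm1}U^\pm\subset U^\pm(\varepsilon')$.
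\end{enumerate}
\end{lem}

\begin{proof}
Let $c=\min(\frac12,e^{-2C_0})$. We claim that, for large $T_0$,
\begin{equation}\label{test}
\bar t(z)\ge T_0\ \text{ and }\ E_o(\xi)\ge ce^{d(o,z)}E_z(\xi)\quad\Longrightarrow\quad\xi\in U^+(\varepsilon').
\end{equation}
Indeed, Lemma \ref{contract} gives $d(Y(T_0),z)\le d(o,z)-T_0+2C_0$. So
$$i(\xi,f^+)\le e^{-T_0}E_{Y(T_0)}(\xi)\le c^{-1}e^{2C_0-2T_0}E_o(\xi).$$
The claim follows because $E_o\asymp i(\cdot,f^+)+i(\cdot,f^-)$, by compactness of $PMF$.

(i) The backward foliation $\eta'$ of $[x,o]$ satisfies $E_o(\eta')=e^{d(x,o)}E_x(\eta')$. It lies in $U^-$ by the mirror image of \eqref{test}. Hence $E_x(\eta')E_x(\xi)\ge i(\eta',\xi)\ge\frac12E_o(\eta')E_o(\xi)$, which is the first assertion. By \eqref{geod} there is $\eta$ with $E_x(\eta)=1$ and $i(\eta,\xi)=E_x(\xi)$. Then $E_o(\eta)\ge E_x(\xi)/E_o(\xi)\ge\frac12e^{d(x,o)}$, so $\eta\in U^-$.

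(ii) Since $\gamma$ passes within $C_0$ of $o$, we have $E_o(\gamma^+)/E_z(\gamma^+)\ge e^{d(x,z)-d(x,o)}\ge e^{d(o,z)-2C_0}$. Apply \eqref{test}, and argue likewise for $\gamma^-$.

(iii) For $\xi\in U^+$, part (i) with $x=g^{-1}o$ gives $E_o(g\xi)\ge\frac12e^{\|g\|}E_{go}(g\xi)$. Apply \eqref{test} with $z=go$, and argue likewise for $g^{-1}$.
\end{proof}

For $c\in G$ and $X\in\mathbf Y\setminus\{cY\}$ let
$$t_c(X)=\sup\{t: cY(t)\in\pi_{cY}(X)\}.$$
Choose $C_1\ge\max(C_0,\Theta)$ such that $|t_c(X)-\bar t(c^{-1}x)|\le C_1$ for all $x\in X$. Finally put $T=T_0+100C_1$.

\section{A Renewal Decomposition of $G$}

Let $c,c'\in G$ and $x,z\in\T$. Write $x\prec c$ if $t_c(x)<-T$, and $c\prec z$ if $t_c(z)>T$. Write $c\prec c'$ if either $c'\in cf^kF$ with $k\ge1$, or
$$cY\ne c'Y,\qquad t_c(c'Y)>T,\qquad t_{c'}(cY)<-T.$$
These relations are $G$-invariant and depend only on the cosets $cF,c'F$. A \emph{cut} of $(x,z)$ is a coset $cF$ with $x\prec c\prec z$. We usually denote it by $c$.

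\begin{lem}\label{order}
\begin{enumerate}
\item[(i)] Let $u\in G\cup\T$. If $u\prec c\prec c'$ then $u\prec c'$. If $c\prec c'\prec u$ then $c\prec u$.
\item[(ii)] The cuts of $(x,z)$ form a finite totally ordered set. For each cut $c$, the point $co$ is within $C_0$ of $[x,z]$.
\item[(iii)] If $c_0\prec\dots\prec c_k$ and $c_0Y=c_kY$, then $c_k\in c_0f^jF$ with $j\ge k$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We prove the first statement; the second is symmetric. If $cY=c'Y$, or if $u\in G$ and $uY=cY$, it follows from $t_{cf^k}=t_c-k\ell_0$. Otherwise let $X$ be the point $u$ or the line $uY$. Then $t_c(X)<-T$ and $t_c(c'Y)>T$. Theorem \ref{proj} gives $\pi_{c'Y}(X)=\pi_{c'Y}(cY)$ and $\pi_X(c'Y)=\pi_X(cY)$, so $u\prec c'$.

(ii) The last assertion is Lemma \ref{contract}, and it implies finiteness. Let $c,c'$ be distinct cuts, with lines $W=cY$ and $W'=c'Y$. If $W=W'$, they induce the same orientation on it and so are comparable. Otherwise one of $d_W(x,W')$ and $d_W(W',z)$ exceeds $\Theta$. By symmetry suppose it is the first. Then $\pi_{W'}(W)=\pi_{W'}(x)$. So $d_{W'}(W,z)>\Theta$, and therefore $\pi_W(W')=\pi_W(z)$. These two equalities give $c\prec c'$.

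(iii) A line $c_mY\ne c_0Y$ would satisfy $t_{c_m}(c_0Y)<-T<T<t_{c_m}(c_kY)$, which is absurd. So all the lines coincide.
\end{proof}

\begin{lem}\label{stable}
For each $R$ there is $k(R)$ with the following property. Let $c_1\prec\dots\prec c_n$ be cuts of $(x,z)$. Suppose that $[x',z']$ passes within $R$ of $x$ and afterwards within $R$ of $z$. Then $c_j$ is a cut of $(x',z')$ whenever $k(R)<j\le n-k(R)$.
\end{lem}

\begin{proof}
Let $x'',z''\in[x',z']$ be the points near $x,z$. By proper discontinuity, all but boundedly many of the cuts $c=c_j$ have $co$ farther than $R+T$ from both $x$ and $z$. Consider such a cut. We have $t_c(x'')\le-T/2$, since otherwise $[x,x'']$ would pass within $C_0$ of $cY(-3T/4)$. Likewise $t_c(z'')\ge T/2$.

It follows that $t_c(x')\le0$. Otherwise both $[x',x'']$ and $[x'',z'']$ would pass within $C_0$ of $cY(-T/4)$. This would put $x''$ within $2C_0$ of that point, contradicting $t_c(x'')\le-T/2$.

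Now let $m>j+T/\ell_0$. If $c_mY=c_jY$, then $x'\prec c_m$ by Lemma \ref{order}(iii). If not, then $d_{c_jY}(x',c_mY)>T$, so $t_{c_m}(x')=t_{c_m}(c_jY)<-T$. Thus $x'\prec c_m$ for all but boundedly many initial $m$. The other end is symmetric.
\end{proof}

By Lemma \ref{order}, $\Gamma=\{g:1\prec g\}$ is a semigroup. Write $u\lessdot v$ if $u\prec v$ and there is no $c\in G$ with $u\prec c\prec v$. Our alphabet is
$$A=\{a\in G:1\lessdot a\}.$$
It contains $f$. Fix points $x_0\prec1\prec z_0$. A chain from $1$ to $g$ consists of cuts of $(x_0,gz_0)$ and so has bounded length. Hence $A$ generates $\Gamma$. We use the same symbol for a word $w\in A^n$ and for its product, and write $|w|=n$.

By Lemma \ref{cones}, or directly if $w\in\langle f\rangle F$, every word satisfies $w^{\pm1}U^\pm\subset U^\pm$ and
\begin{equation}\label{size}
\tfrac14e^{\|w\|}\le\frac{i(\eta,w\xi)}{E_o(\eta)E_o(\xi)}\le e^{\|w\|}\qquad(\eta\in U^-,\ \xi\in U^+).
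\end{equation}
Hence $\|ww'\|=\|w\|+\|w'\|+O(1)$. By Lemmas \ref{cones}(iii) and \ref{order}(iii) there is $n_0$ such that
\begin{equation}\label{deep}
w^{\pm1}U^\pm\subset U^\pm(\varepsilon')\qquad(|w|\ge n_0).
\end{equation}

Given $x,y\in\T$, let $\mathcal P=\{p:x\lessdot p\}$ and $\mathcal Q=\{q:1\lessdot qy\}$. Let $\mathcal R$ be the set of $g$ for which $(x,gy)$ has no cut. Suppose that the cuts of $(x,gy)$ are $c_0\prec\dots\prec c_n$. Each choice of coset representatives gives a factorization
$$g=c_0\,(c_0^{-1}c_1)\cdots(c_{n-1}^{-1}c_n)\,(c_n^{-1}g)\in\mathcal PA^n\mathcal Q.$$
Conversely, by Lemma \ref{order}, the partial products of any such factorization represent exactly the cuts of $(x,gy)$. So for every $\psi\ge0$,
\begin{equation}\label{renewal}
\sum_{g\in G}\psi(g)=\sum_{g\in\mathcal R}\psi(g)+\sum_{n\ge0}|F|^{-n-1}\sum_{p\in\mathcal P,\,w\in A^n,\,q\in\mathcal Q}\psi(pwq).
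\end{equation}
The sets $\mathcal P,\mathcal Q$ are nonempty, since $(x,f^my)$ has cuts for large $m$. Let $G_k$ be the set of $g$ such that $(o,go)$ has at most $k$ cuts.

\begin{prop}\label{tails}
\begin{enumerate}
\item[(i)] The sets $A,\mathcal P,\mathcal Q,\mathcal R$ lie in $G_k$ for some $k=k(x,y)$.
\item[(ii)] There is a finite set $\mathcal E\subset G$ such that each $G_k$ lies in $\mathcal E(A\cup\dots\cup A^n)\mathcal E$ for some $n$. In particular $h(G_k)\le h(A)$.
\item[(iii)] $G$ is statistically convex cocompact if and only if $h(A)<h$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) For $a\in A$, each cut of $(x_0,az_0)$ other than $1$ and $a$ satisfies $x_0\prec c\prec1$ or $a\prec c\prec az_0$. So the number of cuts does not depend on $a$, and Lemma \ref{stable} bounds the number of cuts of $(o,ao)$. For the other sets use the pairs $(x,pz_0)$, $(x_0,qy)$ and $(x,gy)$.

(ii) This is a form of the extension lemma of \cite{Ya}. Take three distinct lines $g_jY$. By Theorem \ref{proj} there is $L$ such that, for every translate $X$ of $Y$, at least two indices $j$ satisfy $X\ne g_jY$ and $|t_{g_j}(X)|\le L$. Given $g\in G$, at most six of the nine pairs $(j,j')$ therefore fail to satisfy
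$$g_jY\ne gg_{j'}Y,\qquad|t_{g_j}(gg_{j'}Y)|\le L,\qquad|t_{gg_{j'}}(g_jY)|\le L.$$
Fix $m>(T+L)/\ell_0$. For a remaining pair we have $g_jf^{-m}\prec gg_{j'}f^m$. Thus $G=\mathcal E\Gamma\mathcal E$ with $\mathcal E$ finite. If $g=ewe'$ with $e,e'\in\mathcal E$, then $(ex_0,ewz_0)$ has more than $|w|$ cuts. For $g\in G_k$, Lemma \ref{stable} now bounds $|w|$.

(iii) Suppose $h(A)<h$, and let $M>C_0$. A geodesic as in the definition of $\mathcal O_M$ has no cuts, by Lemma \ref{order}(ii). So $\mathcal O_M\subset G_{2k(M)}$ and $h(\mathcal O_M)<h$.

Conversely, take $g$ with $gY\ne Y$ and put $g_*=f^mgf^{-m}$. Then $\bar t(g_*^{\pm1}o)=m\ell_0+O(1)$. So $(o,g_*o)$ and $(g_*o,o)$ both have at least $m-O(1)$ cuts. For large $m$, Lemma \ref{stable} shows that $G_k$ lies in the set $H$ of Theorem \ref{yang}. By (i), $h(A)<h$.
\end{proof}

\section{The Transfer Operator}

Let $X^-=U^-\cup\{x:x\prec1\}$ and $X^+=U^+\cup\{z:1\prec z\}$. In the spirit of \cite{Miy}, pair these sets by
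$$\langle\eta,\xi\rangle=i(\eta,\xi),\quad\langle x,\xi\rangle=E_x(\xi),\quad\langle\eta,z\rangle=E_z(\eta),\quad\langle x,z\rangle=e^{d(x,z)},$$
and extend the cross ratio accordingly.

\begin{lem}\label{holder}
There are $C$ and $\theta\in(0,1)$ such that every word $w$ satisfies
$$D_X(w\xi,w\xi')\le C\theta^{|w|}D_X(\xi,\xi')\qquad(X=U^-\text{ or }\cC^-),$$
and $|[u,u';wv,wv']|\le C\theta^{|w|}$ for all $u,u'\in X^-$ and $v,v'\in X^+$.
\end{lem}

\begin{proof}
We have $D_X(w\xi,w\xi')=D_{w^{-1}X}(\xi,\xi')$. So the first claim follows from \eqref{deep} and Lemma \ref{shrink}.

For $u\in X^\pm$ let $I_u=\{u\}$ if $u$ is a foliation, and $I_u=\{\xi\in U^\pm:E_u(\xi)=1\}$ if $u$ is a point. Then
\begin{equation}\label{sup}
\langle u,wv\rangle=\sup\{i(\eta,w\xi):\eta\in I_u,\ \xi\in I_v\}.
\end{equation}
The inequality $\ge$ is \eqref{ext}. Equality follows from Lemma \ref{cones}(i) if exactly one of $u,v$ is a point. If both are, it follows from \eqref{geod} and Lemma \ref{cones}(ii), applied at the cuts $1$ and $w$ of $(u,wv)$. By the first claim,
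$$i(\eta,w\xi)=\frac{i(\eta,wf^+)\,i(f^-,w\xi)}{i(f^-,wf^+)}\,e^{O(\theta^{|w|})}.$$
Taking suprema shows that $\langle u,wv\rangle$ is a function of $u$ times a function of $v$, up to the same error.
\end{proof}

Let $\Sigma=A^{\mathbb N}$, with shift $\sigma$ and cylinders $[w]$. Let $\Omega$ be the union of $\Sigma$ and the set of pairs $(w,v)$, where $w$ is a possibly empty word and $v\in X^+$. We write $v$ for $(\emptyset,v)$. Words act on $\Omega$ by concatenation. Put distinct elements of $\Omega$ at distance $\theta^n$, where $n$ is the number of initial letters they share. Let $\cB$ be the Banach space of bounded Lipschitz functions on $\Omega$.

For $u\in X^-$ put
$$b_u(w,v)=\log\frac{\langle u,wv\rangle}{\langle f^-,wv\rangle}.$$
By Lemma \ref{holder}, $b_u$ extends to $\Omega$ with a Lipschitz constant independent of $u$. Let $\tau_w=b_{w^{-1}f^-}$. Then $\tau_{ww'}(\omega)=\tau_w(w'\omega)+\tau_{w'}(\omega)$. By \eqref{size}, \eqref{sup} and Lemma \ref{cones}(i),
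$$\big|\tau_w-\|w\|\big|\le\log4,\qquad b_x=d(x,o)+O(1),\qquad\log E_z(f^-)=d(o,z)+O(1)$$
for $x\prec1\prec z$. The $\tau_a$, $a\in A$, have a positive lower bound: $\tau_a=\ell_0$ for $a\in fF$, and $\|a\|\ge T_0/2$ for the other letters. Define
\begin{align*}
L_s\varphi(\omega)&=\frac1{|F|}\sum_{a\in A}e^{-s\tau_a(\omega)}\varphi(a\omega),&
\alpha_s&=\frac1{|F|}\sum_{p\in\mathcal P}e^{-sb_{p^{-1}x}},\\
\beta_s(\varphi)&=\sum_{q\in\mathcal Q}E_{qy}(f^-)^{-s}\varphi(qy),&
P_0(s)&=\sum_{g\in\mathcal R}e^{-sd(x,gy)}.
\end{align*}
We have the exact identity
\begin{equation}\label{dist}
d(x,pwqy)=b_{p^{-1}x}(w,qy)+\tau_w(qy)+\log E_{qy}(f^-).
\end{equation}
So \eqref{renewal} becomes
\begin{equation}\label{poincare}
P(s):=\sum_{g\in G}e^{-sd(x,gy)}=P_0(s)+\sum_{n\ge0}\beta_s(L_s^n\alpha_s).
\end{equation}

For $s>h$ the series $P(s)$ converges. By \eqref{renewal} and the triangle inequality this forces $\sum_ae^{-s\|a\|}<|F|$. Hence $\sum_ae^{-h\|a\|}<\infty$. By Proposition \ref{tails}, all four of $L_s,\alpha_s,\beta_s,P_0(s)$ are therefore norm continuous on $\Re s\ge h$ and holomorphic on $\Re s>h(A)$. They are $O(1+|s|)$ on closed vertical strips in these regions.

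Let $s$ be real with $\sum_ae^{-s\|a\|}<\infty$. The Ruelle--Perron--Frobenius theorem for countable full shifts \cite[Chapter 2]{MU} gives $\lambda(s)>0$, a function $\phi_s\asymp1$ and a probability measure $\nu_s$ on $\Sigma$ such that $\nu_s(\phi_s)=1$ and
\begin{equation}\label{rpf}
\lambda(s)^{-n}L_s^n\longrightarrow\phi_s\otimes\nu_s\quad\text{exponentially fast in norm}.
\end{equation}
That theorem concerns functions on $\Sigma$. It holds on $\cB$ too, because $L_s$ has spectral radius at most $\theta\lambda(s)$ on the functions vanishing on $\Sigma$.

By \eqref{poincare}, $P(s)<\infty$ exactly when $\lambda(s)<1$. By continuity $\lambda(h)\le1$, with equality exactly when $P(h)=\infty$. If $h(A)<h$ then equality holds, as otherwise $P$ would converge to the left of $h$.

When $\lambda(h)=1$, write $\phi=\phi_h$, $\nu=\nu_h$ and $\mu=\phi\nu$. The probability measure $\mu$ is $\sigma$-invariant, and
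\begin{equation}\label{gibbs}
\mu[wv]/\mu[w]\asymp|F|^{-|v|}e^{-h\|v\|}
\end{equation}
uniformly in the words $w,v$. Put $\tau(\omega)=\tau_{\omega_1}(\sigma\omega)$ and $\bar\tau=\int\tau\,d\mu\in(0,\infty]$. Finally let
$$p_w(\omega)=|F|^{-|w|}e^{-h\tau_w(\omega)}\phi(w\omega)/\phi(\omega),$$
so that $\sum_{w\in A^n}p_w=1$ for every $n$.

\section{Controlling the Oscillation}

For $\omega\in\Sigma$ let $\xi_\omega$ be an accumulation point of the foliations $\omega_1\cdots\omega_nf^+$, scaled to have intersection number one with $f^-$. By \eqref{deep} it lies in $\cC^+$, and $b_\eta(\omega)=\log i(\eta,\xi_\omega)$ for $\eta\in U^-$. The foliations $\xi_{w\omega}$ and $w\xi_\omega$ define proportional functions on $U^-$. Put
$$D(\omega,\omega')=D_{\cC^-}(\xi_\omega,\xi_{\omega'}),\qquad\Delta(w)=\sup_{\xi,\xi'\in\cC^+}D_{\cC^-}(w\xi,w\xi').$$
The pseudometric $D$ is at most $\Delta(w)$ on $[w]$. For all words $u,w$,
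\begin{equation}\label{Dfacts}
\begin{gathered}
|\tau_u(\omega)-\tau_u(\omega')|\le D(\omega,\omega'),\\
D(u\omega,u\omega')\le C\theta^{|u|}D(\omega,\omega'),\qquad\Delta(uw)\le C\theta^{|u|}\Delta(w).
\end{gathered}
\end{equation}

\begin{lem}\label{uni}
\begin{enumerate}
\item[(i)] For every word $w$ and letter $a$ we have $\Delta(w)>0$ and $\Delta(wa)\ge e^{-C\|a\|}\Delta(w)$.
\item[(ii)] There are $c_0>0$, words $v_1,\dots,v_r$, and for every large $N$ words $u_1,\dots,u_r\in A^N$, with the following property. For any word $w$ and any points $\omega^k\in[wv_k]$, there are $u,u'$ among the $u_j$ and $\omega,\omega'$ among the $\omega^k$ such that
$$c_0\Delta(w)\le|\tau_u(\omega)-\tau_u(\omega')-\tau_{u'}(\omega)+\tau_{u'}(\omega')|\le\Delta(w).$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\hat V$ be the span of the functions $i(\cdot,\xi)|_{U^-}$, $\xi\in U^+$. Let $V$ be the span of the functions $i(\cdot,\xi)|_{\cC^-}$, $\xi\in\cC^+$. Give both the norm $\sup|v|/E_o$. A word acts on them by $(wv)(\eta)=v(w^{-1}\eta)$, with norm at most $e^{\|w\|}$. The space $V$ is an $r$-dimensional subquotient of $\hat V$. By minimality of $r$, the pairing has rank $r$ on $\cC^-\times w\cC^+$. Hence $w$ is invertible on $V$.

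The functions given by simple closed curves in $U^+$ generate a $\Gamma$-invariant subgroup of $\hat V$. It spans $\hat V$ because weighted curves are dense in $MF$. It is discrete because finitely many curves in $U^-$ separate the elements of $\hat V$. So $w$ acts on $\hat V$ by an integer matrix, and the product of its nonzero eigenvalues is a nonzero integer. Each nonzero eigenvalue thus has modulus at least $e^{-\|w\|\dim\hat V}$. This bounds $\det(w|_V)$ from below. Since $\|a\|$ is bounded below on $A$, Cramer's rule gives
\begin{equation}\label{inverse}
\|(a|_V)^{-1}\|\le e^{C\|a\|}\qquad(a\in A).
\end{equation}

Regard elements of $\cC^+$ as vectors in $V$ and elements of $\cC^-$ as vectors in $V^*$, scaled so that $E_o=1$. These vectors are bounded and span, and
\begin{equation}\label{wedge}
e^{[\eta,\eta';w\xi,w\xi']}-1=\frac{(\eta\wedge\eta')(w\xi\wedge w\xi')}{i(\eta,w\xi')\,i(\eta',w\xi)}.
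\end{equation}
By \eqref{size} it follows that $\Delta(w)\asymp e^{-2\|w\|}\|\wedge^2(w|_V)\|$. Now (i) follows from $r\ge2$ and \eqref{inverse}.

Choose $g_1,\dots,g_r\in G$ with $g_kY\ne Y$ such that the $g_kf^+$ lie in $\cC^+$ and form a basis of $V$. This is possible because the limit set is minimal and perfect. For large $m$ the elements $v_k=f^mg_kf^m$ lie in $\Gamma$, and the $v_kf^+$ again form a basis. Write them as words and append many letters $f$. Then, for any points of the cylinders $[v_k]$, the vectors $\xi_\omega$ are uniformly close to this basis.

In the same way we find words $u_j$ such that the $u_j^{-1}f^-$ form a basis of $V^*$. Prefixing letters $f$ does not change this basis, so the $u_j$ can be given any large common length $N$. The expression in (ii) is $|[u^{-1}f^-,u'^{-1}f^-;\xi_\omega,\xi_{\omega'}]|$. By \eqref{wedge}, its maximum is comparable to $e^{-2\|w\|}$ times the largest entry of $\wedge^2(w|_V)$ in these bases. This is comparable to $\Delta(w)$, uniformly in $N$.
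\end{proof}

\begin{prop}\label{dolg}
Suppose $\lambda(h)=1$.
\begin{enumerate}
\item[(i)] For real $t\ne0$ the spectral radius of $L_{h+it}$ on $\cB$ is less than one.
\item[(ii)] If $h(A)<h$, then for each $t_0>0$ there are $C,c>0$ such that
$$\|L_{h+it}^n\|\le C(1+|t|)^Ce^{-cn}\qquad(|t|\ge t_0,\ n\ge0).$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $|t|\ge t_0$. Constants may depend on $t_0$, and in case (i) on $t$. In the first three steps we work on $\Sigma$ with the operator $\cL_t\varphi=\phi^{-1}L_{h+it}(\phi\varphi)$. Thus
$$\cL_t^N\varphi(\omega)=\sum_{u\in A^N}p_u(\omega)z_u(\omega),\qquad z_u(\omega)=e^{-it\tau_u(\omega)}\varphi(u\omega).$$
Since $\phi=\lim L_h^n1$, \eqref{Dfacts} shows that the $\log p_u$ are uniformly Lipschitz for $D$.

\emph{Step 1: majorants.} Call $(\varphi,H)$ a \emph{controlled pair} if $H$ is a positive bounded Borel function, $|\varphi|\le H$, and
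$$|\varphi(\omega)-\varphi(\omega')|\le K|t|D(\omega,\omega')H(\omega)\qquad(\omega,\omega'\in\Sigma).$$
Given such a pair, put $\varphi'=\cL_t^N\varphi$ and $\bar H=(\cL_0^NH^2)^{1/2}$. By \eqref{Dfacts} and the Cauchy--Schwarz inequality, $|\varphi'|\le\bar H$ and
$$|\varphi'(\omega)-\varphi'(\omega')|\le C(1+K\theta^N)|t|D(\omega,\omega')\bar H(\omega),$$
with $C$ independent of $K$ and $N$. Fix $K=4C$ and require $K\theta^N\le1$. For $\varrho\in(0,\frac12)$ define
$$J=\{|\varphi'|^2\le(1-\varrho)\bar H^2\},\qquad H'=(1-\varrho1_J)^{1/2}\bar H.$$
Then $(\varphi',H')$ is again a controlled pair.

\emph{Step 2: cancellation.} We claim that $N$ can be fixed so that, for every $\epsilon_1>0$, there is $\varrho$ for which every controlled pair satisfies
\begin{equation}\label{cancel}
\epsilon_1\le|t|\Delta(w)\le1\quad\Longrightarrow\quad[wv_k]\subset J\ \text{ for some }k.
\end{equation}
Suppose instead that there are points $\omega^k\in[wv_k]\setminus J$ for all $k$. Take $u,u',\omega,\omega'$ from Lemma \ref{uni}(ii). At $\omega$ we have
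$$\sum_{v\in A^N}p_v\big(H(v\omega)^2-|z_v|^2\big)+\sum_{v\in A^N}p_v|z_v-\varphi'|^2=\bar H^2-|\varphi'|^2<2\varrho|\varphi'|^2,$$
and all terms on the left are nonnegative. Let $p_*>0$ be a lower bound for the $p_{u_j}$, and let $\delta=(2\varrho/p_*)^{1/2}$. For small $\delta$ we get
$$z_u(\omega)/z_{u'}(\omega)=1+O(\delta),\qquad H(v\omega)\le2|\varphi(v\omega)|\quad(v=u,u').$$
The same holds at $\omega'$. Since the pair is controlled,
$$\varphi(v\omega')/\varphi(v\omega)=1+O(K\theta^N|t|\Delta(w))\qquad(v=u,u').$$
Put $\vartheta=t(\tau_u(\omega)-\tau_u(\omega')-\tau_{u'}(\omega)+\tau_{u'}(\omega'))$. The last two displays give
$$|e^{i\vartheta}-1|\le C\delta+CK\theta^N|t|\Delta(w).$$
But $c_0|t|\Delta(w)\le|\vartheta|\le1$. This is a contradiction if we first fix $N$ with $CK\theta^N<c_0/4$, and then $\varrho$ with $C\delta<c_0\epsilon_1/4$.

\emph{Step 3: frequency of cancellation.} Start from a controlled pair $(\varphi,1)$ and iterate Step 1, obtaining sets $J_1,J_2,\dots$. Since $\int\psi'\,\cL_0\psi\,d\mu=\int(\psi'\circ\sigma)\psi\,d\mu$,
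\begin{equation}\label{product}
\int|\cL_t^{Nn}\varphi|^2d\mu\le\int\prod_{k=1}^n\big(1-\varrho1_{J_k}(\sigma^{Nk}\omega)\big)\,d\mu(\omega).
\end{equation}
We show that, for a suitable $\epsilon_1$, this is $O(e^{-cn})$ when $n\ge C\log(2+|t|)$.

In case (i), fix one word $w$ with $|t|\Delta(w)\le1$ and take $\epsilon_1=|t|\Delta(w)$. Each $J_k$ contains one of the $r$ cylinders $[wv_j]$. Test for these cylinders at values of $k$ a large fixed distance apart. By \eqref{gibbs} each test succeeds with conditional probability bounded below, and the estimate follows.

In case (ii), for $1\le k\le n$ let $j_k$ be the least $j>Nk$ with $|t|\Delta(\omega_{Nk+1}\cdots\omega_j)\le1$. By \eqref{Dfacts} and the lower bound on $n$, we have $j_k\le2Nn$. By minimality,
$$|t|\Delta(\omega_{Nk+1}\cdots\omega_{j_k-1})\ge c_1:=\min(1,t_0\Delta(\emptyset)).$$
If $k<k'$ and $j_k=j_{k'}=j$, then \eqref{Dfacts} and Lemma \ref{uni}(i) give $c_1\le C\theta^{N(k'-k)}e^{C\|\omega_j\|}$. So a given $j$ equals $j_k$ for at most $C_2\|\omega_j\|$ values of $k$.

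Fix $0<\epsilon<h-h(A)$. By \eqref{gibbs}, the conditional expectation of $\exp(\epsilon\|\omega_j\|1_{\|\omega_j\|>M})$, given the earlier letters, tends to $1$ uniformly as $M\to\infty$. By Markov's inequality we can thus fix $M$ so that
$$C_2\sum_{j\le2Nn}\|\omega_j\|1_{\|\omega_j\|>M}\le n/2$$
outside a set of measure $e^{-cn}$. Call $j$ \emph{good} if $\|\omega_j\|\le M$ and $j=j_k$ for some $k\le n$. Whether $j$ is good depends only on $\omega_1,\dots,\omega_j$. Outside the exceptional set there are at least $n/(2C_2M)$ good times.

Let $j$ be good, and take the least $k$ with $j=j_k$. By Lemma \ref{uni}(i), the word $\omega_{Nk+1}\cdots\omega_j$ satisfies the hypothesis of \eqref{cancel} with $\epsilon_1=c_1e^{-CM}$. So $\sigma^{Nk}\omega\in J_k$ provided that the letters after $\omega_j$ spell a certain one of $v_1,\dots,v_r$, determined by the past. By \eqref{gibbs} this has conditional probability bounded below.

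Select good times greedily, at least $\max|v_j|$ apart. These are stopping times, and distinct times give distinct $k$. Comparison with a binomial variable shows that, outside a set of measure $O(e^{-cn})$, at least $cn$ factors in \eqref{product} equal $1-\varrho$. This proves the estimate.

\emph{Step 4: the operator norm.} Put $s=h+it$. The $\tau_w$ are uniformly Lipschitz on $\Omega$, so
\begin{equation}\label{LY}
\|L_s^n\varphi\|_\infty\le C\|\varphi\|_\infty,\qquad\|L_s^n\varphi\|\le C|s|\,\|\varphi\|_\infty+C\theta^n\|\varphi\|.
\end{equation}
Let $\|\varphi\|\le1$ and $n\ge C\log(2+|t|)$, and fix $\omega^0\in\Sigma$. Then $L_s^n\varphi$ is uniformly within $C\theta^n$ of
$$\psi=|F|^{-n}\sum_{w\in A^n}\varphi(w\omega^0)e^{-s\tau_w}.$$
By \eqref{Dfacts}, $(\psi/(C\phi),1)$ is a controlled pair. So Step 3 gives $\nu(|L_s^{(N+1)n}\varphi|)\le Ce^{-cn}$. Applying \eqref{rpf} to the function $|L_s^{(N+1)n}\varphi|$ gives $\|L_s^{(N+2)n}\varphi\|_\infty\le C|s|e^{-cn}$. Then \eqref{LY} gives $\|L_s^{(N+3)n}\varphi\|\le C|s|^2e^{-cn}$. Intermediate powers, and powers below $C\log(2+|t|)$, are covered by \eqref{LY} at the cost of a further power of $|s|$.
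\end{proof}

\begin{cor}\label{strip}
Suppose $h(A)<h$. There are $\kappa,c,C,\rho_0>0$ such that, for $|\Re s-h|\le\kappa$,
\begin{align*}
\|L_s^n\|&\le C|s|^Ce^{-cn}&&\text{if }|s-h|\ge\rho_0,\\
\|L_s^n-\lambda(s)^n\phi_s\otimes\nu_s\|&\le Ce^{-cn}&&\text{if }|s-h|\le2\rho_0.
\end{align*}
On the latter disc $\lambda,\phi_s,\nu_s$ are holomorphic, $\nu_s(\phi_s)=1$, and $\lambda(s)=1$ only at $s=h$. Moreover $\lambda'(h)=-\bar\tau$.
\end{cor}

\begin{proof}
The statements on the disc follow from \eqref{rpf} by analytic perturbation theory. Away from it, consider half discs of a small fixed radius with diameter on the line $\Re s=h$. The function $\log\|L_s^n\|$ is subharmonic. It is at most $C\log(2+|s|)+Cn$ on the half disc, and at most $C\log(2+|s|)-cn$ on the diameter. The two constants theorem gives the claim within a fixed distance $\kappa$ of the center.
\end{proof}

\section{Exact Asymptotics for Orbit Growth}

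\begin{proof}[Proof of Theorem \ref{main}, (a)$\Rightarrow$(b)]
By Proposition \ref{tails}, $h(A)<h$. By \eqref{poincare} and Corollary \ref{strip}, $P$ extends meromorphically to a half plane $\Re s>h-\kappa$, with polynomial growth. Its only pole is simple and lies at $h$. Neither $\kappa$ nor the degree of growth depends on $x,y$. Lemma \ref{tauber} gives the asymptotic, with leading constant
\begin{equation}\label{const}
c(x,y)=\frac{\nu(\alpha_h)\,\beta_h(\phi)}{h\bar\tau}.
\end{equation}
This is a positive function of $x$ times a positive function of $y$. It is symmetric because $N_G$ is. Hence $c(x,y)=\Lambda(x)\Lambda(y)$ with $\Lambda(x)=c(x,x)^{1/2}$. The function $\Lambda$ is $G$-invariant, and $\log\Lambda$ is $h$-Lipschitz by the triangle inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
If $P(h)<\infty$, the limit is zero by dominated convergence. So assume $\lambda(h)=1$. We show that the limit is \eqref{const}, read as zero if $\bar\tau=\infty$. The properties of $\Lambda$ then follow as above. The argument is modelled on the classical renewal theorem \cite{Fe}.

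Fix $\omega\in\Omega$. For a function $\Psi$ on $\Omega\times\R$ put
$$\cU_R(\Psi)=\sum_w|F|^{-|w|}e^{-h\tau_w(\omega)}\Psi(w\omega,\tau_w(\omega)-R),$$
summed over all words. The $p_w(\omega)$ are the transition probabilities of a Markov chain, along which $\tau_w(\omega)$ increases by a definite amount at each step. Hence, uniformly in $R$ and $\omega$,
\begin{equation}\label{bounded}
|\cU_R(\Psi)|\le C\sum_{j\in\mathbb Z}\sup_{\Omega\times[j,j+1]}|\Psi|.
\end{equation}
Let $\cU$ be the limit of $\cU_R$ along an ultrafilter with $R\to\infty$, and let $\varphi\in\cB$. Suppose that $\psi(u)=\int\chi(t)e^{-itu}dt$ with $\chi\in C_c^\infty(\R\setminus\{0\})$. By Proposition \ref{dolg}(i) and the Riemann--Lebesgue lemma,
$$\cU_R(\varphi\otimes\psi)=\int\chi(t)e^{itR}\big((1-L_{h+it})^{-1}\varphi\big)(\omega)\,dt\longrightarrow0.$$
So the translation bounded measure $\psi\mapsto\cU(\varphi\otimes\psi)$ has Fourier transform supported at $0$. It is therefore a multiple $m(\varphi)$ of Lebesgue measure, where $m$ is a positive functional.

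Let $b\in\cB$ be real. Use a Lipschitz partition of unity on whose pieces $b$ is nearly constant, and approximate from above and below. This gives
\begin{equation}\label{shifted}
\cU\big(\varphi(\omega')\psi(u+b(\omega'))\big)=m(\varphi)\int\psi
\end{equation}
for directly Riemann integrable $\psi$. Splitting off the first letter of $w$, and using \eqref{bounded} and \eqref{shifted}, we get $m=m\circ L_h$. By \eqref{rpf}, $m=m(\phi)\nu$.

The Markov chain crosses the level $R>0$ exactly once, so
$$\phi(\omega)=\sum_{a\in A}\cU_R\Big(|F|^{-1}e^{-h\tau_a(\omega')}\phi(a\omega')1_{-\tau_a(\omega')<u\le0}\Big).$$
The term indexed by $a$ is $O(\|a\|e^{-h\|a\|})$. By the same approximation it tends to $m(\phi)\int_{[a]}\tau\,d\mu$. If $\bar\tau<\infty$, the series converges uniformly and $m(\phi)=\phi(\omega)/\bar\tau$. If $\bar\tau=\infty$, the partial sums show that $m(\phi)=0$. In both cases the limit does not depend on the ultrafilter.

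Finally, $e^{-hR}1_{u\le R}=e^{-hu}\psi(u-R)$ with $\psi(u)=e^{hu}1_{u\le0}$. Insert this into \eqref{renewal} using \eqref{dist}. The set $\mathcal R$ contributes $o(1)$. For fixed $p,q$ the sum over $w$ converges by \eqref{shifted} with $\omega=qy$, and it is $O(e^{-h\|p\|-h\|q\|})$ by \eqref{bounded}. Dominated convergence gives \eqref{const}.
\end{proof}

\section{Necessity of Statistical Convex Cocompactness}

The implication (b)$\Rightarrow$(c) is trivial, so the following completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main}, (c)$\Rightarrow$(a)]
By (c), $P(h+z)=\Phi(z)/z$, where $\Phi$ is holomorphic near $0$ and $\Phi(0)>0$. In particular $\lambda(h)=1$. Put
$$I(z)=\int_\Sigma\int_0^{\tau}e^{-zu}\,du\,d\mu\qquad(\Re z>0).$$
We will show that this integral converges for some $z<0$. By \eqref{gibbs} this gives $h(A)<h$, and Proposition \ref{tails} then gives (a).

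\emph{Step 1: an equation for $I$.} Write $L_h=\phi\otimes\nu+Q$, so that $Q\phi=0$, $\nu Q=0$ and $1-Q$ is invertible. Put $\delta=L_{h+z}-L_h$, which tends to $0$ with $z$, and $\cG=(1-Q-\delta)^{-1}$. For small $z>0$,
$$(1-L_{h+z})^{-1}=\cG+\frac{\cG\phi\otimes\nu\cG}{1-\nu\cG\phi},\qquad1-\nu\cG\phi=-\nu\delta\phi-\nu\delta\cG\delta\phi.$$
Also $-\nu\delta\phi=zI(z)$. Substituting into \eqref{poincare} and solving for $I$ gives
\begin{equation}\label{fixed}
I(z)=z\,\nu\Big(\frac\delta z\,\cG\,\frac\delta z\,\phi\Big)+\frac{\beta(\cG\phi)\,\nu(\cG\alpha)}{\Phi(z)-z\big(P_0+\beta(\cG\alpha)\big)},
\end{equation}
where $\alpha,\beta,P_0$ are evaluated at $h+z$.

\emph{Step 2: majorants.} Let $\epsilon>0$ and $\rho\ge0$ be small, and let $k\in\mathbb N$. For a function $\Xi$ holomorphic near $\epsilon$, with values in a Banach space, put
$$\jet{\Xi}=\sum_{j\le k}\|\Xi^{(j)}(\epsilon)\|\rho^j/j!.$$
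This seminorm is submultiplicative, and $\jet z\le\epsilon+\rho$. The constants below do not depend on $\epsilon,\rho,k$. For $u\ge0$ put
$$\chi(u)=\jet{e^{-zu}}=e^{-\epsilon u}\sum_{j\le k}\frac{(\rho u)^j}{j!},\qquad\bar\chi(u)=\int_0^{u+1}\chi.$$
We have $e^{-v}\chi(u)\le\chi(u+v)\le\chi(u)\chi(v)$. Hence $\chi\le C\bar\chi$ and $\bar\chi(u+v)\le C\bar\chi(u)\bar\chi(v)$. Each derivative of the integrand of $I$ has constant sign, so
$$W:=1+\jet I=1+\int_\Sigma\int_0^\tau\chi(u)\,du\,d\mu.$$
By \eqref{gibbs}, $\sum_ae^{-h\|a\|}\bar\chi(\|a\|)\le CW$. By Proposition \ref{tails}(i) and (ii), the corresponding sums over $\mathcal P,\mathcal Q,\mathcal R$ are at most $CW^n$ for some fixed $n\ge2$.

Let $b\in\cB$ be real, with bounded Lipschitz constant and $b=u_0+O(1)$ for some $u_0\ge0$. Differentiating under the integral sign gives
$$\jet{(e^{-(h+z)b}-e^{-hb})/z}=\jet{e^{-hb}{\textstyle\int_0^b}e^{-zu}du}\le Ce^{-hu_0}\bar\chi(u_0).$$
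Summing, we obtain
\begin{equation}\label{major}
\jet{\delta/z}\le CW,\qquad\jet{(\Xi(h+z)-\Xi(h))/z}\le CW^n\quad(\Xi=\alpha,\beta,P_0).
\end{equation}

\emph{Step 3: continuity in $\rho$.} At $\rho=0$, \eqref{fixed} and \eqref{major} give $W\le C\|\delta(\epsilon)\|W+C$. So $W$ is bounded there for all small $\epsilon$.

Now suppose that $(\epsilon+\rho)W^n\le c_2$, where $c_2$ is a small constant. By \eqref{major}, $\jet\delta$ is small and $\jet\alpha,\jet\beta,\jet{P_0}$ are bounded. The Neumann series bounds $\jet\cG$. The denominator in \eqref{fixed} differs from $\Phi(0)$ by a function of small seminorm, so its reciprocal has bounded seminorm. The first term of \eqref{fixed} has seminorm at most $C(\epsilon+\rho)W^2\le C$. Thus there is $C_3$ such that $W\le C_3$ at $\rho=0$, and
$$(\epsilon+\rho)W^n\le c_2\quad\Longrightarrow\quad W\le C_3.$$
Choose a small $\rho_1$ with $2\rho_1(2C_3)^n\le c_2$, and take $\epsilon=\rho_1/2$. For $0\le\rho\le\rho_1$ the continuous function $W$ of $\rho$ takes no value in $(C_3,2C_3]$. So $W\le C_3$ at $\rho=\rho_1$, for every $k$. Letting $k\to\infty$ gives $\int\int_0^\tau e^{\rho_1u/2}\,du\,d\mu<\infty$.
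\end{proof}

\section{Counting Closed Geodesics}

We now prove Theorem \ref{closed}, so we assume $h(A)<h$. A \emph{cut} of an oriented axis $\gamma$ is a coset that is a cut of $(\gamma(-s),\gamma(s))$ for all large $s$. Call $\gamma$ \emph{marked} if it has a cut. Write $\ell(\gamma)$ for the length of the closed geodesic, and put
$$Z_n(s)=|F|^{-n}\sum_{w\in A^n}e^{-s\tau_w(w^\infty)}.$$

\begin{lem}\label{zeta}
For $\Re s>h$,
$$\sum_{n\ge1}\frac{Z_n(s)}n=\sum_\gamma\sum_{k\ge1}\frac{e^{-sk\ell(\gamma)}}k,$$
where $\gamma$ runs over the marked closed geodesics.
\end{lem}

\begin{proof}
Let $w$ be a nonempty word. Then $\|w^n\|=n\tau_w(w^\infty)+O(1)$, so $E_o(w^{\pm n}f^\pm)\to\infty$ by \eqref{size}. Suppose that a power of $w$ fixed a curve. That curve would have zero intersection with the projective accumulation points of both sequences $w^{\pm n}f^\pm$. These lie in $\overline{U^\pm}$ and so fill, a contradiction. Hence $w$ is pseudo-Anosov, with translation length $\tau_w(w^\infty)$. Lemma \ref{stable}, applied to the cuts $w^j$ of $(w^{-n}x_0,w^nz_0)$, shows that $1$ is a cut of its axis.

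Now let $\gamma$ be a marked axis. By Lemma \ref{order}, its cuts are totally ordered with finite intervals, and any coset between two cuts is a cut. If $g$ translates $\gamma$ forward and $c$ is a cut, then $c\prec gc$. Otherwise, for each $s$ and all large $n$, we would have $\gamma(s)\prec g^nc\prec c$, contradicting $c\prec\gamma(s)$ for large $s$. So the cuts are ordered like $\mathbb Z$, and a translation by $\ell(\gamma)$ shifts them by some $m\ge1$. The finite group $F_\gamma$ fixing $\gamma$ pointwise fixes every cut.

Words in $A^n$ correspond to $G$-orbits of tuples $(c_0,\dots,c_n)\in G^{n+1}$ with $c_{j-1}\lessdot c_j$. The entries of such a tuple are consecutive cuts of the axis $\gamma$ of $g=c_nc_0^{-1}$. So $n=km$, where $g$ translates by $k\ell(\gamma)$.

Given $\gamma$ and $k$, a tuple is specified by its first cut, by representatives $c_0,\dots,c_{n-1}$, and by one of the $|F_\gamma|$ possible elements $g$. The stabilizer of the oriented axis acts freely on these tuples, so it has $m|F|^n$ orbits. Their total weight is $m|F|^n\cdot|F|^{-n}/n=1/k$.
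\end{proof}

The next lemma is a form of Ruelle's lemma, as used in \cite{PS}.

\begin{lem}\label{trace}
After decreasing $\kappa$ and $c$, we have $Z_n(s)=O(|s|^Ce^{-cn})$ in the first region of Corollary \ref{strip}, and $Z_n(s)=\lambda(s)^n+O(e^{-cn})$ in the second.
\end{lem}

\begin{proof}
Let $m=\lfloor n/2\rfloor$ and $\lambda_*=\lambda(h-\kappa)$. Note that $\lambda_*\to1$ as $\kappa\to0$. For $u\in A^m$ choose $\omega^u\in[u]$ and put $\psi_u=|F|^{-m}e^{-s\tau_u}$. The $\tau_w$ are uniformly Lipschitz, so
$$Z_n(s)=\sum_u(L_s^{n-m}\psi_u)(\omega^u)+O(|s|\theta^m\lambda_*^n),\qquad\sum_u\|\psi_u\|\le C|s|\lambda_*^m.$$
This gives the first estimate. In the second region the sum equals $\lambda(s)^{n-m}\nu_s(\sum_u\phi_s(\omega^u)\psi_u)$, up to an exponentially small error. Moreover
$$\Big\|\sum_u\phi_s(\omega^u)\psi_u-L_s^m\phi_s\Big\|\le C\theta^m\lambda_*^m.$$
Since $\nu_s(L_s^m\phi_s)=\lambda(s)^m$ and $|\lambda(s)|\le\lambda_*$, the second estimate follows.
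\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
Differentiate the identity of Lemma \ref{zeta}. By Lemma \ref{trace} and Cauchy's estimates,
$$\sum_\gamma\sum_{k\ge1}\ell(\gamma)e^{-sk\ell(\gamma)}-\frac1{s-h}$$
extends holomorphically, with polynomial growth, to a half plane $\Re s>h-\kappa$. Lemma \ref{tauber} gives
$$\sum_{k\ell(\gamma)\le R}\ell(\gamma)=e^{hR}/h+O(e^{(h-\kappa')R}).$$
The terms with $k\ge2$ contribute $O(Re^{hR/2})$. Partial summation now gives the asserted formula for the marked closed geodesics.

Every marked axis passes within $C_0$ of $Go$. Suppose that an unmarked axis $\gamma$ meets $B_M(o)$, and let $g$ translate it by $\ell(\gamma)\le R$. Then $\|g\|\le R+2M$, and $g\in G_{2k(M)}$ by Lemma \ref{stable}. By Proposition \ref{tails}(ii) there are $O_M(e^{h'R})$ such axes, for any fixed $h'\in(h(A),h)$. This proves the first statement.

If $G$ is convex cocompact, all axes lie in the weak hull of the limit set, on which $G$ acts cocompactly \cite{FM}. So for large $M$ every closed geodesic has been counted. For $G=Mod(S)$, Eskin and Mirzakhani \cite{EM} proved that for each $\epsilon>0$ there is a compact subset of moduli space missed by only $O(e^{(h-1+\epsilon)R})$ closed geodesics of length at most $R$. Taking $\epsilon=1/2$ completes the proof.
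\end{proof}

\begin{thebibliography}{ABEM}
\bibitem[AH]{AH} F. Arana-Herrera, \emph{Effective mapping class group dynamics I: Counting lattice points in Teichm\"uller space}, arXiv:2010.03123.
\bibitem[ACT]{ACT} G. Arzhantseva, C. Cashen, J. Tao, \emph{Growth tight actions}, Pacific J. Math. 278 (2015).
\bibitem[ABEM]{ABEM} J. Athreya, A. Bufetov, A. Eskin, M. Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. 161 (2012).
\bibitem[AGY]{AGY} A. Avila, S. Gou\"ezel, J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).
\bibitem[BBFS]{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara, A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019); arXiv:1711.08722.
\bibitem[CK]{CK} I. Choi, D. M. Kim, \emph{Non-arithmeticity of length spectra of subgroups of mapping class groups}, arXiv:2605.13064.
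\bibitem[CS]{CS} M. Chow, P. Sarkar, \emph{Exponential prime orbit theorems for Anosov subgroups}, arXiv:2408.11274.
\bibitem[DMS]{DMS} B. Delarue, D. Monclair, A. Sanders, \emph{Locally homogeneous Axiom A flows I: projective Anosov subgroups and exponential mixing}, arXiv:2403.14257.
\bibitem[Do]{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).
\bibitem[EM]{EM} A. Eskin, M. Mirzakhani, \emph{Counting closed geodesics in moduli space}, J. Mod. Dyn. 5 (2011).
\bibitem[EMR]{EMR} A. Eskin, M. Mirzakhani, K. Rafi, \emph{Counting closed geodesics in strata}, arXiv:1206.5574.
\bibitem[FM]{FM} B. Farb, L. Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. 6 (2002).
\bibitem[Fe]{Fe} W. Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol. II, Wiley, 1971.
\bibitem[Ge]{Ge} I. Gekhtman, \emph{Dynamics of convex cocompact subgroups of mapping class groups}, arXiv:1204.1741.
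\bibitem[GM]{GM} I. Gekhtman, B. Ma, \emph{Dynamics of subgroups of mapping class groups}, arXiv:2311.03779.
\bibitem[HM]{HM} J. Hubbard, H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).
\bibitem[Ken]{Ken} D. G. Kendall, \emph{Unitary dilations of Markov transition operators, and the corresponding integral representations for transition-probability matrices}, in Probability and Statistics: The Harald Cram\'er Volume, 1959.
\bibitem[Ker]{Ker} S. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).
\bibitem[La]{La} S. Lalley, \emph{Renewal theorems in symbolic dynamics, with applications to geodesic flows, non-Euclidean tessellations and their fractal limits}, Acta Math. 163 (1989).
\bibitem[LP]{LP} J. Li, W. Pan, \emph{Exponential mixing of geodesic flows for geometrically finite hyperbolic manifolds with cusps}, Invent. Math. 231 (2023).
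\bibitem[Ma]{Ma} G. Margulis, \emph{On Some Aspects of the Theory of Anosov Systems}, Springer, 2004.
\bibitem[MU]{MU} R. D. Mauldin, M. Urba\'nski, \emph{Graph Directed Markov Systems}, Cambridge Univ. Press, 2003.
\bibitem[McP]{McP} J. McCarthy, A. Papadopoulos, \emph{Dynamics on Thurston's sphere of projective measured foliations}, Comment. Math. Helv. 64 (1989).
\bibitem[Mi1]{Mi1} Y. Minsky, \emph{Teichm\"uller geodesics and ends of hyperbolic 3-manifolds}, Topology 32 (1993).
\bibitem[Mi2]{Mi2} Y. Minsky, \emph{Quasi-projections in Teichm\"uller space}, J. Reine Angew. Math. 473 (1996).
\bibitem[Mir]{Mir} M. Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. 168 (2008).
\bibitem[Miy]{Miy} H. Miyachi, \emph{Unification of extremal length geometry on Teichm\"uller space via intersection number}, Math. Z. 278 (2014).
\bibitem[PH]{PH} R. Penner, J. Harer, \emph{Combinatorics of Train Tracks}, Princeton Univ. Press, 1992.
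\bibitem[PS]{PS} M. Pollicott, R. Sharp, \emph{Exponential error terms for growth functions on negatively curved surfaces}, Amer. J. Math. 120 (1998).
\bibitem[Ro]{Ro} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).
\bibitem[St]{St} L. Stoyanov, \emph{Spectra of Ruelle transfer operators for Axiom A flows}, Nonlinearity 24 (2011).
\bibitem[Th]{Th} W. Thurston, \emph{The Geometry and Topology of Three-Manifolds}, Princeton lecture notes.
\bibitem[Ya]{Ya} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019); arXiv:1612.03648.
\end{thebibliography}

\end{document}
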